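\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\ut}{\tilde u}
\newcommand{\vt}{\tilde v}
\newcommand{\eb}{\bar e}
\newcommand{\one}{\mathrm{I}}
\newcommand{\two}{\mathrm{II}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{\bf\Large Sonic shocks and attached rarefaction waves\\
for viscous systems without genuine nonlinearity:\\
profiles and asymptotic stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
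\maketitle

\begin{abstract}
We consider one-dimensional symmetric hyperbolic-parabolic systems of
conservation laws near a state at which genuine nonlinearity fails to first
order. Examples are viscoelasticity with a non-convex stress and the
compressible Navier--Stokes equations with a non-convex equation of state.
Their Riemann solutions may contain a sonic shock, whose viscous profile has
an algebraic tail, with a rarefaction fan of the same family attached to it.
We prove that weak waves of this kind are asymptotically stable, up to a
shift, under small $H^2$ perturbations. The family is arbitrary, the shock and
the fan have independent strengths, and other families may carry shocks, fans
or composite waves at the same time. No zero mass condition, spatial
localization or spectral hypothesis is required. The proof uses a center
manifold reduction and weights made from the profile to reduce the energy
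estimate to one scalar inequality of Poincar\'e type.
\end{abstract}

\begin{description}
\item[{\it Keywords:}] Non-convex flux; degenerate viscous shock; composite
wave; physical viscosity; center manifold; weighted energy method.
\item[{\it 2020 Mathematics Subject Classification:}] 35B35; 35B40; 35L65; 35L67.
\end{description}

\section{Introduction and main result}

\subsection{Formulation of the problem}

This paper deals with the Cauchy problem
\begin{gather}
u_t+f(u)_x=(B(u)u_x)_x,\qquad x\in\R,\ t>T, \label{eq}\\
u(T,x)=u_0(x). \label{ic}
\end{gather}
Here $u\in\R^n$, and the flux $f$ and the possibly singular viscosity matrix
$B$ are smooth near a fixed state $u_*$. If $u_0$ has different limits at
$x=\pm\infty$, the solution is expected to approach a viscous version of the
Riemann solution of $u_t+f(u)_x=0$.

We are interested in systems which are not genuinely nonlinear. The basic
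example is
\begin{equation}
u_{1,t}-u_{2,x}=0,\qquad u_{2,t}+P(u_1)_x=(\nu(u_1)u_{2,x})_x,
\qquad P'<0,\quad \nu>0, \label{psys}
\end{equation}
near a point where $P''=0\ne P'''$. It describes a viscoelastic bar, or a
barotropic fluid with a non-convex pressure. The Riemann solution of such a
system may contain a \emph{sonic} (or degenerate) shock, whose speed equals the
characteristic speed on one side. A rarefaction fan of the same family is then
in general attached to that side.

For the scalar equation with cubic flux, the stability of this composite wave
was proved by Huang, Wang and Zhang \cite{hwz1}. For systems with more than one
characteristic family it has, to our knowledge, remained open, even for
\eqref{psys}. There are three obstacles. The shock profile is compressive in
one part and expansive in another, and its sonic tail decays only like
$|x|^{-1}$. The speeds of the shock and of the edge of the fan coincide, so the
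two waves do not separate. Finally, the coupling with the other families can
be of first order in the wave strength, while the compression and the
expansion are only of second order.

Our starting point is the study of the transonic outflow problem by Kawashima,
Nakamura, Nishibata and Zhu \cite{knnz}. Their degenerate boundary layer is
governed by a Riccati equation on a center manifold, and its slow tail gives a
term of good sign in the energy identity. They also show that a monotone weight
made from the reduced profile strongly damps all non-characteristic components,
so that only a scalar coefficient in the characteristic direction has to be
examined. The tail of a sonic shock obeys the same Riccati equation. We carry
this mechanism over to the whole shock layer and to the fan.

\subsection{Structural conditions and wave patterns}

We assume the usual conditions for symmetric dissipative systems
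\cite{kaw,sk}.

\begin{description}
\item[{[A1]}] The matrix $A:=Df$ has real eigenvalues
$\lambda_1<\dots<\lambda_n$ at $u_*$.

\item[{[A2]}] The first $n_1$ rows of $B$ vanish, where $0\le n_1<n$. There are
a smooth change of variables $u=u(v)$,
$v=(v^\one,v^\two)\in\R^{n_1}\times\R^{n-n_1}$, and a smooth invertible matrix
$\Sigma(v)$ with the following properties. The matrix $A^0:=\Sigma\,Du$ is
block diagonal, symmetric and positive definite, $A^1:=\Sigma A\,Du$ is
symmetric, and $B^0:=\Sigma B\,Du=\operatorname{diag}(0,b)$ with $b$ symmetric
and positive definite.

\item[{[A3]}] No eigenvector of $A(u_*)$ lies in the kernel of $B(u_*)$.
\end{description}

Let $r_j(u)$ be unit right eigenvectors of $A(u)$ and let $l_j(u)$ be the dual
left eigenvectors. We put
\[
\kappa_j:=r_j\cdot\nabla\lambda_j,\qquad B_{jk}:=l_jBr_k,\qquad
\mu_j:=B_{jj}(u_*).
\]
With $\zeta:=(Du)^{-1}r_j$ we have
$\mu_j=\langle B^0\zeta,\zeta\rangle/\langle A^0\zeta,\zeta\rangle>0$.
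A family which carries a wave is called \emph{active}. For each active family
$p$, and only for these, we assume

\begin{description}
\item[{[A4]}] At $u_*$ we have $(\kappa_p,\,r_p\cdot\nabla\kappa_p)\ne(0,0)$,
and the upper left $n_1\times n_1$ block of $A^1-\lambda_pA^0$ is invertible.
\end{description}

Thus an active field is genuinely nonlinear or has a simple inflection. The
second part of [A4] is the standard condition under which the profile equation
is a regular ordinary differential equation; compare \cite{mz}.

Both families of \eqref{psys} satisfy these conditions, with $v=u$ and
$\Sigma=\operatorname{diag}(-P',1)$. So do the acoustic families of the
Navier--Stokes--Fourier system in Lagrangian coordinates. There one takes $v$ to
be the specific volume $\tau$, the velocity and the temperature $\vartheta$.
One needs positive specific heat, viscosity and heat conductivity, a pressure
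with $P_\tau<0$ and $P_\vartheta\ne0$, and that the second and third
$\tau$-derivatives of the pressure along the isentrope do not both vanish.

A \emph{$p$-shock} is a triple $(u_-,u_+,\sigma)$ with $u_+\ne u_-$ on the
$p$-Hugoniot curve of $u_-$ which satisfies Liu's entropy condition \cite{liu}:
the speed $\sigma$ does not exceed the shock speed at any point of that curve
between $u_-$ and $u_+$. A \emph{$p$-fan} is a wave $\Gamma(x/t)$,
$s_-\le x/t\le s_+$, where $\Gamma$ is an integral curve of $r_p$ with
$\lambda_p(\Gamma(s))=s$ and $\kappa_p(\Gamma(s))\ne0$ on $[s_-,s_+]$.
A \emph{wave pattern} is a Riemann solution $u^r(x/t)$ in which each active
family $p$ carries one of the following:
\begin{itemize}
\item[(S)] a $p$-shock, sonic or not;
\item[(R)] a $p$-fan;
\item[(C)] a $p$-shock with $\sigma=\lambda_p(u_+)$ followed by a $p$-fan
starting at $u_+$, or a $p$-shock with $\sigma=\lambda_p(u_-)$ preceded by a
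$p$-fan ending at $u_-$.
\end{itemize}
Its amplitude is $\ep:=\sup|u^r-u_*|$. If all families satisfy [A4], as for
\eqref{psys}, then Liu's solution of any Riemann problem near $u_*$ is of this
form, unless an edge of a fan lies exactly on the hypersurface $\kappa_p=0$
(see \cite{lef,liu}).

\subsection{Main results}

We first record the existence of the shock profiles. This is known
\cite{ffr,mp,pego}, but we derive it again since finer information is needed.

\begin{proposition}\label{pro-ex}
Assume {\rm [A1]--[A4]} and let $\ep$ be small. Every $p$-shock of the pattern
has a traveling wave solution $U_p(x-\sigma t)$ of \eqref{eq} with
$U_p(\pm\infty)=u_\pm$. It is unique up to translation among those staying near
$u_*$. At most one end is sonic. At a non-sonic end $U_p$ converges
exponentially, and at a sonic end $|U_p(\xi)-u_\pm|$ is comparable to
$|\xi|^{-1}$.
\end{proposition}

We extend each $\Gamma_p$ by constants outside $[s_-,s_+]$. For shifts
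$X=(X_p)$, one for each shock, the viscous wave pattern is defined by
\begin{equation}\label{ubar}
\begin{aligned}
\bar u(t,x;X):={}&u^r(-\infty)
+\sum_{\rm shocks}\bigl\{U_p(x-\sigma_pt-X_p)-U_p(-\infty)\bigr\}\\
&+\sum_{\rm fans}\int_0^1
\Bigl\{\Gamma_p\Bigl(\frac{x+x'}{t}\Bigr)-\Gamma_p(-\infty)\Bigr\}\,dx'.
\end{aligned}
\end{equation}
The average in $x'$ serves only to round the corners of the fans. The main
result is the following.

\begin{theorem}\label{th-main}
Assume {\rm [A1]--[A4]}. There is $\ep_0>0$, depending only on the system and
$u_*$, such that for every wave pattern with $\ep\le\ep_0$ there are positive
constants $\ep_1$, $T_0$ and $C_*$ with the following property. If
\[
T\ge T_0,\qquad N_0:=\|u_0-\bar u(T,\cdot\,;0)\|_{H^2}\le\ep_1,
\]
then \eqref{eq}, \eqref{ic} has a unique global solution in the class of
Lemma {\rm\ref{local}}. Moreover, there are shifts $X_p\in C^1([T,\infty))$
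with $X_p(T)=0$ such that
\begin{gather}
\sup_{t\ge T}\|u(t)-\bar u(t,\cdot\,;X(t))\|_{H^2}\le C_*(N_0+T^{-1/4}),
\label{stab}\\
\lim_{t\to\infty}\Bigl\{\|u(t)-\bar u(t,\cdot\,;X(t))\|_{W^{1,\infty}}
+\sum_p\bigl(|\dot X_p(t)|+t^{-1/2}|X_p(t)|\bigr)\Bigr\}=0. \label{conv}
\end{gather}
\end{theorem}

For a single shock the parameter $T$ disappears.

\begin{theorem}\label{th-shock}
Assume {\rm [A1]--[A4]}. Let $U$ be the profile of a $p$-shock, sonic or not,
with $\ep\le\ep_0$. If $\|u_0-U\|_{H^2}$ is small enough, then the solution of
\eqref{eq} with $u(0)=u_0$ is global. For a suitable shift $X(t)=o(\sqrt t)$ it
satisfies
\[
\sup_{t\ge0}\|u(t)-U(\cdot-\sigma t-X(t))\|_{H^2}\le C_*\|u_0-U\|_{H^2},
\]
and the same difference tends to zero in $W^{1,\infty}$ as $t\to\infty$.
\end{theorem}

\begin{remark}
(i) No relation between the strengths of the waves is imposed. In particular,
the fan in (C) may be much stronger than its shock. Both orientations in (C)
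are covered, and $p$ need not be an extreme family.

(ii) Since \eqref{eq} is autonomous, $T$ is only a label. The condition
$T\ge T_0$ means that in the initial data the fans are already spread out and
waves of different families are far apart. The constants $\ep_1$ and $T_0$
depend on the pattern.

(iii) We do not treat strong waves or contact discontinuities. Linearly
degenerate fields may be present, but they must be inactive.
\end{remark}

\noindent{\bf Related results.}
For scalar equations with a non-convex flux, Matsumura and Nishihara \cite{mn}
proved the stability of single shock profiles, including sonic ones. The
attached composite wave was first treated in \cite{hwz1}, for the cubic flux,
a shock of any strength and a weak fan. Kang, Kwon and Shim \cite{kks} studied
large perturbations of the scalar composite wave, and Hu and Song \cite{hs}
considered the scalar equation with Cattaneo's law.

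For the viscoelastic system, Kawashima and Matsumura \cite{km} and Nishihara
\cite{nish} proved the stability of non-degenerate and degenerate profiles,
respectively, under a zero mass condition. Fries \cite{fr1,fr2} treated weak
non-sonic shocks of non-convex modes in strictly parabolic systems. Howard
\cite{how} showed for sonic shocks of systems of two equations that spectral
stability implies nonlinear stability; see also \cite{hz}. The result for
systems closest to ours is the recent paper of Huang, Wang and Zhang
\cite{hwz2}. It concerns a Liu shock and a rarefaction wave of the non-convex
viscoelastic system which belong to two \emph{different} families, and hence
move apart. For genuinely nonlinear fields, we refer to Kang, Vasseur and Wang
\cite{kvw1,kvw2} for composite waves in gas dynamics and to
\cite{kmv,mz,meng} for general systems.

Besides the mechanism of \cite{knnz}, we use several known devices. Separate
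weights for the characteristic components go back to Goodman \cite{good}. A
dynamical shift combined with a Poincar\'e inequality in the profile variable is
due to Kang and Vasseur \cite{kv1,kv2}. The functional in Section \ref{sec-int}
is a version, for quadratic densities, of the transversal interaction potential
of Glimm \cite{glimm} and Bianchini and Bressan \cite{bb}; it is also related to
bilinear virial identities \cite{pv}. The cross terms in Section \ref{sec-der}
are compensating functionals in the sense of \cite{kaw,sk}; compare \cite{hum}.

\bigskip
\noindent{\bf Outline of the paper.}
In Section \ref{sec-prof} we prove Proposition \ref{pro-ex} and show that the
reduced profile equation is uniformly close to a cubic one. We then construct
an approximate solution in which a gap of width $\sqrt t$ is opened between a
shock and its fan. The gap costs an error which is integrable in time, and it
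leaves enough room for the shift. Section \ref{sec-en} contains the
{\it a priori} estimate and the proofs of the theorems.

\bigskip
\noindent{\bf Notations.}
We write $\|\cdot\|$ for the norm of $L^2(\R)$. Integrals without limits are
taken over $x\in\R$. The positive constants $C$ and $c$, and those implied by
$O(\cdot)$, depend only on the system and $u_*$. The constants $C_*$ and $c_*$,
and those implied by $O_*(\cdot)$, may also depend on the wave pattern. No
constant depends on $T$, $t$ or the solution.

\section{Existence of shock profile}\label{sec-prof}

\subsection{Reformulation of profile equation}

A profile of a $p$-shock solves
\begin{equation}
B(U)U'=f(U)-\sigma U-q,\qquad q=f(u_-)-\sigma u_-. \label{ode}
\end{equation}
We regard $\pi=(\sigma,q)$ as a parameter. It lies within $O(\ep)$ of
$\pi_*:=(\lambda_p(u_*),f(u_*)-\lambda_p(u_*)u_*)$.

Since the first $n_1$ rows of $B\,Du=\Sigma^{-1}B^0$ vanish, $\Sigma^{-1}$ and
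$\Sigma$ are block lower triangular. Hence, by [A4], the first $n_1$ equations
of \eqref{ode}, which are algebraic, can be solved for $v^\one$. The others form
a regular differential equation for $v^\two$. An eigenvalue $\gamma$ of its
linearization at $(u_*,\pi_*)$ satisfies
\[
(A^1-\lambda_pA^0)\zeta=\gamma B^0\zeta,\qquad \zeta^\two\ne0 .
\]
The Hermitian product with $\zeta$ shows that $\gamma$ is real. The eigenspace
of $\gamma=0$ corresponds to $r_p$. There is no Jordan chain, because
$(A-\lambda_p)\xi=Br_p$ would imply $\mu_p=0$.

The center manifold theorem with parameters \cite{carr} therefore gives a
locally invariant curve and a reduced equation
\[
U=\Phi(z,\pi),\qquad z:=l_p(u_*)(U-u_*),\qquad z'=g(z,\pi),
\]
of class $C^{10}$, say. This curve contains every solution of \eqref{ode} which
stays near $u_*$ on the whole line, and in particular the equilibria. At
$(0,\pi_*)$ we have $\Phi_z=r_p(u_*)$ and $g=g_z=0$. Invariance means that
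\begin{equation}
B(\Phi)\Phi_z\,g=f(\Phi)-\sigma\Phi-q. \label{inv}
\end{equation}
Differentiating in $z$ and multiplying by $l_j(\Phi)$, we get
\[
(\lambda_j(\Phi)-\sigma)\,l_j\Phi_z=(l_jB\Phi_z)\,g_z+l_j(B\Phi_z)_z\,g .
\]
Since $l_p\Phi_z$ is close to $1$ and $|\lambda_j-\sigma|\ge c$ for $j\ne p$,
it follows that
\begin{equation}
\lambda_p(\Phi)-\sigma=\alpha g_z+\beta g,\qquad
l_j(\Phi)\Phi_z=O(|g|+|g_z|)\quad(j\ne p). \label{red}
\end{equation}
Here $\alpha$ and $\beta$ are $C^8$ functions of $(z,\pi)$ and
$\alpha(0,\pi_*)=\mu_p$.

Take $\pi=\pi_*$. Differentiating the first relation at $z=0$ gives
$\kappa_p(u_*)=\mu_pg_{zz}(0,\pi_*)$. If this number vanishes, then $g=O(z^3)$
and $\Phi_z=(1+O(z))r_p(\Phi)+O(z^2)$. Hence
$\pd_z\lambda_p(\Phi)=z\,(r_p\cdot\nabla\kappa_p)(u_*)+O(z^2)$, and so
\begin{equation}
(r_p\cdot\nabla\kappa_p)(u_*)=\mu_p\,g_{zzz}(0,\pi_*)
\qquad\text{if }\kappa_p(u_*)=0. \label{g3}
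\end{equation}
By [A4], either $|g_{zz}|\ge c$ or $|g_{zzz}|\ge c$ near $(0,\pi_*)$. Thus
$g(\cdot,\pi)$ has at most three zeros there, counted with multiplicity, and at
most two if $\kappa_p(u_*)\ne0$.

Let $z_\pm$ be the coordinates of $u_\pm$. For the moment fix $u_-$, let
$\sigma$ vary and put $q=f(u_-)-\sigma u_-$. Then $g=(z-z_-)\hat g(z,\sigma)$,
and \eqref{red} gives $\hat g(z_-,\sigma)=(\lambda_p(u_-)-\sigma)/\alpha$.
Hence $\hat g_\sigma\le-c$, and $\hat g$ has the sign of $\hat\sigma(z)-\sigma$
for a function $\hat\sigma$. The zeros of $g$ are the states which satisfy the
Rankine--Hugoniot relation, so $\hat\sigma$ is the shock speed along the
$p$-Hugoniot curve. Liu's condition therefore says that $g/(z_+-z_-)\ge0$
between $z_-$ and $z_+$. An interior zero would be double and would bring the
number of zeros to four. Consequently
\begin{equation}
g/(z_+-z_-)>0\quad\text{strictly between $z_-$ and $z_+$}. \label{pos}
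\end{equation}
This proves the existence and uniqueness in Proposition \ref{pro-ex}.

\subsection{Estimates for shock profile}

For a given $p$-shock we set $\Delta:=z_+-z_-$ and $\delta:=|\Delta|\le C\ep$.
For $y\in[0,1]$ let
\[
\Psi(y):=\Phi(z_-+y\Delta,\pi),\qquad h(y):=g(z_-+y\Delta,\pi)/\Delta .
\]
The profile is $U_p=\Psi(Y)$, where $Y'=h(Y)$ and $Y(0)=1/2$. We put
\begin{gather*}
\theta_0:=h'(0)\ge0,\qquad \theta_1:=-h'(1)\ge0,\qquad
\rho:=\theta_0+\theta_1,\\
h_0(y):=\theta_0\,y(1-y)^2+\theta_1\,y^2(1-y).
\end{gather*}
By \eqref{red}, the left end is sonic exactly when $\theta_0=0$, and the right
end exactly when $\theta_1=0$. For a fan we put
\[
\ell:=\int_{s_-}^{s_+}|\Gamma'|\,ds\le C\ep,\qquad
L:=\int_{s_-}^{s_+}|\Gamma'|^2\,ds .
\]

\begin{lemma}\label{lm-prof}
If $\ep$ is small, then
\begin{gather}
c\delta^2\le\rho\le C\delta,\qquad h=(1+O(\delta))h_0,\qquad
\|h-h_0\|_{C^4}\le C\delta\rho, \label{p1}\\
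|\lambda_p(\Psi)-\sigma|\le C\rho,\qquad
\frac{d}{dy}\lambda_p(\Psi)=\mu_ph_0''+O(\ep\rho), \label{p2}\\
\|\Psi'\|_{C^4}\le C\delta,\qquad l_p(\Psi)\Psi'=(1+O(\ep))\Delta,\qquad
l_j(\Psi)\Psi'=O(\delta\rho)\quad(j\ne p). \label{p3}
\end{gather}
In case {\rm (C)}, the attached fan satisfies $L\le C|\log\delta|$.
\end{lemma}

\begin{proof}
In terms of divided differences, $h=y(1-y)\theta(y)$ with
$\theta(y)=-\Delta\cdot g[z_-,z_+,z_-+y\Delta]$. Thus $\theta(0)=\theta_0$,
$\theta(1)=\theta_1$, $|\theta^{(k)}|\le C\delta^{k+1}$ for $k\le4$, and
\begin{equation}
\theta_0-\theta_1=\delta^2\,g[z_-,z_-,z_+,z_+]. \label{dd}
\end{equation}
If $|g_{zz}|\ge c$, then $\rho\ge c\delta$. If $|g_{zzz}|\ge c$, then
$\rho\ge|\theta_0-\theta_1|\ge c\delta^2$. The function $\theta$ differs from
its linear interpolant by $O(\delta^3)y(1-y)$, and the interpolant is at least
$\rho y(1-y)$. This gives \eqref{p1}. Since $g=h\Delta$, $g_z=h'$ and
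$\alpha=\mu_p+O(\ep)$, the estimates \eqref{p2} and \eqref{p3} follow from
\eqref{red}.

In case (C), $g$ has three zeros, so $\kappa_p(u_*)=0$. At the sonic end we have
$h=h'=0$ and $h_0''=2\rho$. There $\Psi'$ is parallel to $r_p$ by \eqref{red},
and \eqref{p2} yields $|\kappa_p|\ge c\rho/\delta\ge c\delta$. Let $\tau$ be the
arc length along the fan, measured from the sonic state. If $\theta_1=0$, then
$\lambda_p$ increases with $\tau$, so that
$d|\kappa_p|/d\tau=r_p\cdot\nabla\kappa_p$. If $\theta_0=0$, then $\lambda_p$
decreases and $d|\kappa_p|/d\tau=-r_p\cdot\nabla\kappa_p$. By \eqref{g3} and
\eqref{dd}, $r_p\cdot\nabla\kappa_p$ has the sign of $\theta_0-\theta_1$. Hence
$|\kappa_p|\ge c(\delta+\tau)$ in both cases, and
$L=\int_0^\ell|\kappa_p|^{-1}d\tau\le C|\log\delta|$.
\end{proof}

Since $\rho>0$, at most one end is sonic. If $\theta_0>0$, then $Y$ and its
derivatives decay exponentially at $-\infty$. If $\theta_0=0$, then $h$ has a
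double zero at $0$, and $Y'=h(Y)$ gives
\begin{equation}
Y(\xi)\ge c_*|\xi|^{-1},\qquad |Y^{(k)}(\xi)|\le C_*|\xi|^{-k-1}
\qquad(\xi\le-1,\ 0\le k\le4). \label{tail}
\end{equation}
The same holds for $1-Y$ at $+\infty$. The proof of Proposition \ref{pro-ex} is
complete.

\subsection{Approximate wave pattern}

Let $t\ge T$, and let $X_p$ be $C^1$ functions with
\begin{equation}
|X_p(t)|\le\sqrt t. \label{room}
\end{equation}
We introduce three kinds of intervals in $x$, called \emph{zones}. Each zone has
an index, a speed $s$, and a nondecreasing function $y(t,\cdot)$ which equals
$0$ to its left and $1$ to its right. At the same time we define the approximate
solution $\ut$.

\smallskip
\emph{Shock zones.} For a $p$-shock put $\xi:=x-\sigma t-X_p(t)$. The zone is
$\{|\xi|<\sqrt t\}$, its index is $p$, and $s:=\sigma$. Fix a smooth even
function $\chi$, nonincreasing on $[0,\infty)$, which equals $1$ on
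$[-\frac12,\frac12]$ and is positive exactly on $(-1,1)$. We set
\[
y:=\begin{cases}
\chi(\xi/\sqrt t)\,Y(\xi),&\xi\le0,\\
1-\chi(\xi/\sqrt t)\,(1-Y(\xi)),&\xi\ge0,
\end{cases}
\qquad \ut:=\Psi(y).
\]

\emph{Fan zones.} For a $p$-fan the zone is
$\{s_-t+3\sqrt t<x<s_+t-3\sqrt t\}$ and its index is $p$. Fix a smooth
nondecreasing function $\Xi$ with $\Xi(\xi)=0$ for $\xi\le3$ and $\Xi(\xi)=\xi$
for $\xi\ge4$. On the left and the right half of the zone we set, respectively,
\[
s:=s_-+\frac1{\sqrt t}\,\Xi\Bigl(\frac{x-s_-t}{\sqrt t}\Bigr),\qquad
s:=s_+-\frac1{\sqrt t}\,\Xi\Bigl(\frac{s_+t-x}{\sqrt t}\Bigr).
\]
Both equal $x/t$ away from the edges. We then define
\[
\ut:=\Gamma(s),\qquad
y:=\int_{s_-}^{s}\Bigl(\frac{|\Gamma'|}{2\ell}+\frac{|\Gamma'|^2}{2L}\Bigr)ds'.
\]

\emph{Buffer zones.} For $1\le j<n$ put
$s:=(\lambda_j(u_*)+\lambda_{j+1}(u_*))/2$. The zone is $\{|x-st|<\sqrt T\}$, its
index is $j+\frac12$, and $y$ is a fixed smooth monotone function of
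$(x-st)/\sqrt T$. These zones contain no wave and are used only for the weights.

\smallskip
Let $\ep$ be small and let $T$ be large depending on the pattern. By
\eqref{room}, a shock zone lies in $\{|x-\sigma t|<2\sqrt t\}$. Hence the zones
are disjoint, also in case (C), and their indices are nondecreasing from left to
right. Outside the shock and fan zones we let $\ut$ be the corresponding
constant state; in the gap of a composite wave this is the sonic state.

We write $\dot X(t,x)$ for the function which equals $\dot X_p(t)$ in the
$p$-shock zone and $0$ outside the shock zones. We also put
\[
a:=\sum_{k=1}^4|\pd_x^k\ut|,\qquad
\eb:=t^{-3/2}\mathbf 1_{E(t)}+t^{-2}\mathbf 1_{\text{fan zones}},
\]
where $E(t)$ is the set of points within distance $4\sqrt t$ of one of the
points $\sigma t$, $s_\pm t$. Note that
\begin{equation}
\|\eb(t)\|\le C_*t^{-5/4},\qquad \eb\le 2t^{-3/2}. \label{ebar}
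\end{equation}

\begin{lemma}\label{lm-app}
For $T$ large, depending on the pattern, we have
\begin{gather}
\ut_t+f(\ut)_x-(B(\ut)\ut_x)_x=-\dot X\ut_x+e,\qquad
|e|+|e_x|+|e_{xx}|\le C_*\eb, \label{res}\\
\|\ut(t)-\bar u(t,\cdot\,;X(t))\|_{H^2}\le C_*t^{-1/4}. \label{close}
\end{gather}
In every zone,
\begin{equation}
|y_t+(s+\dot X)y_x|+|\ut_t+(s+\dot X)\ut_x|\le C_*\eb. \label{trans}
\end{equation}
In a shock zone,
\begin{equation}
(1-C\delta)h_0(y)\le y_x\le C\rho,\qquad |\ut_x|\le C\delta y_x,\qquad
a\le C\delta y_x+C_*\eb. \label{zs}
\end{equation}
In a fan zone, $\lambda_p(\ut)=s$ and
\begin{equation}
c_*y_x\le s_x\le \frac Ct,\qquad |\ut_x|\le2\ell y_x,\qquad
|\ut_x|^2\le2Ls_xy_x,\qquad a\le|\ut_x|+C_*\eb. \label{zf}
\end{equation}
\end{lemma}

\begin{proof}
In a shock zone, \eqref{inv} gives
\[
e=\Psi'(y)\{y_t+(\sigma+\dot X)y_x\}
+\bigl\{B(\Psi(y))\Psi'(y)\,(h(y)-y_x)\bigr\}_x .
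\]
For $|\xi|\le\sqrt t/2$ we have $y=Y$ and $y_x=h(y)$. Thus $e=0$ there, and
\eqref{trans} and \eqref{zs} follow from Lemma \ref{lm-prof}.

Let $-\sqrt t<\xi<-\sqrt t/2$; the other side is symmetric. If the end is
sonic, \eqref{tail} and the double zero of $h$ give
$\pd_x^ky=O_*(t^{-(k+1)/2})$ for $k\le4$ and
$\pd_x^k(h(y))=O_*(t^{-1-k/2})$ for $k\le3$. Otherwise these quantities are
exponentially small in $\sqrt t$. Moreover
\[
y_t+(\sigma+\dot X)y_x=-\tfrac12\,\xi\,t^{-3/2}\chi'(\xi/\sqrt t)\,Y
\]
is $O_*(t^{-3/2})$ together with its first two $x$-derivatives. This proves
\eqref{res}, \eqref{trans} and the upper bounds in \eqref{zs}. For the lower
bound we use $y_x\ge\chi h(Y)$ and
\[
\chi h_0(Y)\ge(1-Y)^2\,\chi Y(\theta_0+\theta_1Y)\ge(1-Y)^2h_0(\chi Y),
\]
where $Y\le C_*T^{-1/2}\le\delta$.

In a fan zone, $e=\Gamma'(s)(s_t+ss_x)-(B(\ut)\ut_x)_x$. Where $s=x/t$, the
first term vanishes and $\pd_x^k\ut=O_*(t^{-k})$. Near the edges,
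$\pd_x^ks=O(t^{-(k+1)/2})$ for $k\ge1$, and $s_t+ss_x$ is $t^{-3/2}$ times a
fixed smooth function of $(x-s_\pm t)/\sqrt t$. This gives \eqref{res},
\eqref{trans} and the bounds for $s_x$ and $a$. The rest of \eqref{zf} is
immediate from the definition of $y$. In a buffer zone $y_t+sy_x=0$.

Finally we compare $\ut$ with \eqref{ubar} wave by wave. The difference
$\Psi(Y)-\Psi(y)$ is supported in $|\xi|\ge\sqrt t/2$ and is $O_*(|\xi|^{-1})$
with two derivatives. For a fan, the difference and its first two derivatives
are $O_*(t^{-1/2})$ on a set of length $O(\sqrt t)$, are $O_*(t^{-1})$ on a set
of length $O(t)$, and vanish elsewhere. This proves \eqref{close}.
\end{proof}

\section{Energy estimate}\label{sec-en}

We decompose the perturbation as
\[
u-\ut=\sum_{j=1}^n\vp_j\,r_j(\ut),\qquad \vp:=(\vp_1,\dots,\vp_n),\qquad
\omega:=v-\vt,
\]
where $v$ and $\vt$ correspond to $u$ and $\ut$ under the change of variables in
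[A2]. From now on $\lambda_j$, $l_j$, $r_j$ and $B_{jk}$ are evaluated at $\ut$.
The shift of the $p$-shock is defined by
\begin{equation}
\dot X_p=-\frac{5\mu_p\rho}{\Delta}\int y_x\,\vp_p\,dx,\qquad X_p(T)=0,
\label{shift}
\end{equation}
where $y$, $\rho$ and $\Delta$ belong to that shock.

Since $\Sigma$ is block lower triangular, \eqref{eq} is equivalent to
\begin{equation}
v_t+\cA(v)v_x=\cB(v)v_{xx}+\gamma(v)[v_x,v_x]. \label{normal}
\end{equation}
Here $\cA:=(A^0)^{-1}A^1$, $\cB:=(A^0)^{-1}B^0$, and $\gamma(v)$ is a symmetric
bilinear map with $\gamma^\one=0$. This is a symmetric hyperbolic system for
$v^\one$ coupled with a strongly parabolic system for $v^\two$. Its local $H^2$
theory \cite{kaw} applies after a smooth function with the same end states is
subtracted. For given $u$, the right-hand side of \eqref{shift} is continuous in
$t$ and Lipschitz in $X_p$. We thus have the following standard statement.

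\begin{lemma}\label{local}
Let $t_0\ge T$ and $|X_p(t_0)|\le\sqrt{t_0}/2$, and let
$\|u(t_0)-\ut(t_0)\|_{H^2}$ be sufficiently small. Then \eqref{eq} and the
differential equations in \eqref{shift} have a unique solution on
$[t_0,t_0+\tau_0]$ with
\[
\omega\in C([t_0,t_0+\tau_0];H^2),\qquad
\omega^\two\in L^2(t_0,t_0+\tau_0;H^3),\qquad X_p\in C^1,
\]
and \eqref{room} holds there. The time $\tau_0>0$ does not depend on $t_0$.
\end{lemma}

The characteristic component in a shock layer is controlled by the next
inequality. It is uniform from the Burgers case $\theta_0=\theta_1$ up to the
two sonic cases.

\begin{lemma}\label{lm-poin}
Let $\psi\in C([0,1])\cap C^1((0,1))$ and $\bar\psi:=\int_0^1\psi\,dy$. Then
\begin{equation}
\int_0^1\Bigl(\frac{19}{20}\,h_0\,\psi_y^2+\frac12\,h_0''\,\psi^2\Bigr)dy
+5\rho\,\bar\psi^2\ \ge\ \frac\rho8\int_0^1\psi^2\,dy. \label{poin}
\end{equation}
\end{lemma}

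\begin{proof}
The inequality is linear in $(\theta_0,\theta_1)$, and $y\mapsto1-y$ exchanges
these two parameters. So we may take $h_0=y^2(1-y)$ and $\rho=1$. Then
$h_0''/2=1-3y$.

The operator $\psi\mapsto-y^{-1}(h_0\psi_y)_y$ is symmetric on the polynomials in
$L^2(y\,dy)$. It maps $y^k$ to $k(k+2)y^k-k(k+1)y^{k-1}$, so its eigenvalues are
$0,3,8,\dots$. Hence every polynomial satisfies
\[
\int_0^1h_0\psi_y^2\,dy\ge
3\int_0^1y\psi^2\,dy-6\Bigl(\int_0^1y\psi\,dy\Bigr)^2 .
\]
This extends to $H^1(0,1)$ by density. It extends to our $\psi$ by freezing
$\psi$ outside $[\tau,1-\tau]$ and letting $\tau\to0$. Next,
$\int_0^1y\psi\,dy=\bar\psi/2+\int_0^1(y-\frac12)\psi\,dy$, so that
\[
6\Bigl(\int_0^1y\psi\,dy\Bigr)^2
\le\frac92\bar\psi^2+9\Bigl(\int_0^1(y-\tfrac12)\psi\,dy\Bigr)^2
\le\frac92\bar\psi^2+\frac34\int_0^1\psi^2\,dy .
\]
Therefore
\[
\int_0^1\bigl(h_0\psi_y^2+(1-3y)\psi^2\bigr)dy
\ge\frac14\int_0^1\psi^2\,dy-\frac92\bar\psi^2 .
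\]
We multiply this by $19/20$ and use $1-3y\ge-2$ for the remaining $1/20$ of the
potential term. Since $\frac{19}{80}-\frac1{10}\ge\frac18$, we obtain
\eqref{poin}.
\end{proof}

For a solution on $[T,T_1]$ we put $N:=\sup_{T\le t\le T_1}\|\vp(t)\|_{H^2}$.

\begin{proposition}\label{pro-ap}
There is $\ep_0>0$ such that for every pattern with $\ep\le\ep_0$ there is
$\ep_2>0$ with the following property. If a solution on $[T,T_1]$ satisfies
\eqref{room} and $N+T^{-1/4}\le\ep_2$, then
\begin{equation}
N^2+\int_T^{T_1}\Bigl(\|\vp_x\|^2+\|\omega^\two_{xxx}\|^2
+\sum_p\dot X_p^2\Bigr)dt
\le C_*\bigl(\|\vp(T)\|_{H^2}^2+T^{-1/2}\bigr). \label{apri}
\end{equation}
\end{proposition}

The proof occupies Sections \ref{sec-w}--\ref{sec-der}, in which these
hypotheses are in force. The letter $\eta$ stands for any quantity of the form
\[
C\ep^{1/10}+C_*(N+T^{-1/4}).
\]
It is made small by choosing first $\ep_0$ and then $\ep_2$. We use freely that
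$|\vp|+|\vp_x|\le CN$, $|\dot X|\le C_*N\le1$ and $a+|e|\le1$. Each of $\vp$ and
$\omega$ is a smooth function of $\ut$ and of the other, and they vanish
together. Hence the $H^2$ norms of $u-\ut$, $\vp$ and $\omega$ are equivalent,
and
\begin{equation}
c|\vp|\le|\omega|\le C|\vp|,\qquad |\omega_x|\le C(|\vp_x|+a|\vp|),\qquad
|\vp_x|\le C(|\omega_x|+a|\vp|). \label{equiv}
\end{equation}
The top order computations are justified as usual by Friedrichs mollifiers.

\subsection{Weights and remainder terms}\label{sec-w}

To each family $j$ we assign a number $m_j\in(0,1]$. We take $m_j:=\delta^{1/4}$
if the family contains a shock, $m_j:=\ep/(1+L)$ if it contains only a fan, and
$m_j:=1$ if it is inactive. By Lemma \ref{lm-prof}, every $p$-fan satisfies
\begin{equation}
m_pL\le C\ep^{1/5}. \label{mL}
\end{equation}
Writing $y_{j+1/2}$ for the function $y$ of a buffer zone, we define
\[
w_j:=m_j+\sum_{\text{zones of index}\,<\,j}(1-y)
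+\sum_{\text{zones of index}\,>\,j}y,\qquad
m:=m_1+\sum_{j=1}^{n-1}(m_{j+1}-m_j)\,y_{j+1/2}.
\]
Thus the $j$-th component has a small weight near its own wave. This will
compensate for the strong coupling mentioned in the introduction.

Between the buffer zones $j-\frac12$ and $j+\frac12$ we have $w_j=m=m_j$, and
beyond them $w_j\ge1$. In the buffer zone $j+\frac12$ we have $w_j=m_j+y\ge m$,
and similarly in the zone $j-\frac12$. Hence
\begin{equation}
c_*\le m\le1,\qquad m\le w_j\le C,\qquad |m_t|+|m_x|\le CT^{-1/2}. \label{wm}
\end{equation}
In a zone of index $p\ne j$, the number $\lambda_j-s-\dot X$ has the sign of
$j-p$ and is bounded away from zero. So \eqref{trans} gives
\begin{equation}
w_{j,t}+\lambda_jw_{j,x}\le-cy_x+C_*\eb,\qquad
|w_{j,t}|+|w_{j,x}|\le Cy_x+C_*\eb. \label{wsign}
\end{equation}
Elsewhere $w_j$ is locally constant.

In a zone of index $p$ we put $|\vp^\perp|^2:=\sum_{j\ne p}\vp_j^2$; in a buffer
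zone this is $|\vp|^2$. We define
\[
G:=y_x|\vp^\perp|^2+
\begin{cases}
m\rho\,y_x\vp_p^2&\text{in a shock zone},\\
m\,s_x\vp_p^2&\text{in a fan zone},\\
0&\text{in a buffer zone},
\end{cases}
\]
and $G:=0$, $y_x:=0$ outside the zones. The dissipation is $D:=D_0+D_1$, where
\[
D_0:=\int(G+m|\vp_x|^2)\,dx,\qquad
D_1:=\int m^{-1}\bigl(|\omega_{xx}|^2+|\omega^\two_{xxx}|^2\bigr)dx .
\]
From \eqref{zs}, \eqref{zf}, \eqref{shift} and the Schwarz inequality we have
\begin{equation}
(|\ut_x|+y_x)|\vp|^2\le C_*G,\qquad
\delta^2\dot X_p^2\le C\rho\,m_p^{-1}D_0. \label{GX}
\end{equation}
The lower order terms are collected in the function
\[
Z:=a(|\vp|+|\dot X|)+(a+N)|\vp_x|+|\vp|^3
+\sum_j(|w_{j,t}|+|w_{j,x}|)|\vp_j|+|e|+|e_x|+|e_{xx}| .
\]
We denote by $\cR$ any quantity satisfying
\[
|\cR|\le\eta D+C_*(N+T^{-1/4})\,t^{-5/4}.
\]

\begin{lemma}\label{lm-rem}
We have $a+N\le\eta m^2$ and
\begin{equation}
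\|m^{-3/2}Z\|\le\eta D_0^{1/2}+C_*t^{-5/4}. \label{Z}
\end{equation}
Moreover,
\begin{gather}
\int m^{-1}Z\bigl(|\vp_x|+|\omega_x|+|\omega_{xx}|+|\omega^\two_{xxx}|+Z\bigr)dx
=\cR, \label{rem1}\\
C_*\int\bigl\{\eb|\vp|+y_x(|\vp|+|\dot X|)|\vp|^2\bigr\}dx=\cR. \label{rem2}
\end{gather}
\end{lemma}

\begin{proof}
In a shock zone $a\le C\delta^2+C_*T^{-3/2}$ and $m^2=\delta^{1/2}$. Elsewhere
$a\le C_*/T$. This gives the first claim, which takes care of the term
$(a+N)|\vp_x|$ in \eqref{Z}. The cubic term is bounded by
\begin{equation}
\||\vp|^3\|\le\|\vp\|_{L^\infty}^2\|\vp\|\le CN^2\|\vp_x\|, \label{six}
\end{equation}
and the terms with $e$ by \eqref{ebar}.

The other terms of $Z$ vanish outside the zones, and we estimate them up to
$C_*\eb$. In a fan or buffer zone they are at most $Cy_x|\vp|$, and
$y_x^2|\vp|^2\le C_*T^{-1/2}G$. In a shock zone they are at most
$Cy_x(\delta|\vp_p|+|\vp^\perp|+\delta|\dot X_p|)$. There we use
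$y_x\le C\rho\le C\delta$, $m^4=\delta$ and \eqref{GX} to get
\begin{gather*}
m^{-3}y_x^2(\delta^2\vp_p^2+|\vp^\perp|^2)
\le C(\delta^2m^{-4}+\rho m^{-3})G\le C\delta^{1/4}G,\\
\int_{\rm zone}m^{-3}y_x^2\,\delta^2\dot X_p^2\,dx
\le C\rho^2m_p^{-4}D_0\le C\delta D_0 .
\end{gather*}
This proves \eqref{Z}. The estimate \eqref{rem1} follows from \eqref{Z},
\eqref{equiv}, the Schwarz inequality and
$t^{-5/4}D^{1/2}\le T^{-1/4}D+T^{-1}t^{-5/4}$. Finally, \eqref{rem2} follows from
\eqref{ebar} and \eqref{GX}.
\end{proof}

\subsection{Estimate for transversal interactions}\label{sec-int}

By \eqref{res} we have $(u-\ut)_t+\mathcal F_x=\dot X\ut_x-e$, where
$\mathcal F:=f(u)-f(\ut)-B(u)u_x+B(\ut)\ut_x$. Taylor's formula gives
\[
l_j\mathcal F=\lambda_j\vp_j+Q_j-\sum_kB_{jk}\vp_{k,x}+H_j,\qquad
|H_j|\le C(a|\vp|+|\vp||\vp_x|+|\vp|^3),
\]
with a quadratic form $Q_j=\sum_{k,l}Q_{jkl}(\ut)\vp_k\vp_l$. We multiply the
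equation by $l_j$ and use \eqref{trans}. The result is
\begin{equation}
\vp_{j,t}+(l_j\mathcal F)_x=-\sum_kc_{jk}\vp_k+\dot X\,l_j\ut_x+R_j,\qquad
c_{jk}:=(\lambda_k-s)\,l_j(r_k)_x, \label{comp}
\end{equation}
where $c_{jk}=0$ outside the zones and
\[
|R_j|\le C|\ut_x|\bigl(|\vp_x|+|\vp|^2+(a+|\dot X|)|\vp|\bigr)+C_*\eb .
\]
If instead we expand $\mathcal F_x$ and use $|\ut_t|\le C(a+|e|)$, we obtain
\begin{equation}
\vp_{j,t}=-\lambda_j\vp_{j,x}+O(|\omega_{xx}|+Z). \label{nondiv}
\end{equation}

The weights $w_j$ differ from each other even at spatial infinity. Hence the
cubic terms cannot be removed by an entropy, and we estimate them by means of
\[
\Pi:=\sum_{k<l}|\vp_k\vp_l| .
\]
We have $\vp_{j,x}\vp_j^2=(\vp_j^3/3)_x$, and
$\vp_{j,x}\vp_k^2=(\vp_j\vp_k^2)_x-2\vp_j\vp_k\vp_{k,x}$ for $k\ne j$. Therefore
\[
\vp_{j,x}Q_j=(\vp_j\hat Q_j)_x+O(|\vp_x|\Pi+|\ut_x||\vp|^3),\qquad
\hat Q_j:=\tfrac13Q_{jjj}\vp_j^2+\sum_{k\ne j}Q_{jkk}\vp_k^2 .
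\]
Multiplying \eqref{comp} by $\vp_j$, we arrive at
\begin{equation}\label{bal}
\begin{aligned}
&\Bigl(\frac{\vp_j^2}2\Bigr)_t+\Bigl(\frac{\lambda_j\vp_j^2}2+\vp_jF_j\Bigr)_x
+\sum_kB_{jk}\vp_{j,x}\vp_{k,x}=V_j+S_j,\\
&V_j:=-\tfrac12\lambda_{j,x}\vp_j^2-\sum_kc_{jk}\vp_j\vp_k
+\dot X\vp_j\,l_j\ut_x .
\end{aligned}
\end{equation}
Here $F_j:=l_j\mathcal F-\lambda_j\vp_j-\hat Q_j$ and
$S_j=\vp_{j,x}H_j+\vp_jR_j+O(|\vp_x|\Pi+|\ut_x||\vp|^3)$. By \eqref{GX} and
Lemma \ref{lm-rem},
\begin{equation}\label{FS}
\begin{gathered}
|F_j|\le C(|\vp|^2+|\vp_x|+Z),\\
\int|V_j|\,dx\le C_*D_0,\qquad \int|S_j|\,dx\le C\|\vp_x\|\|\Pi\|+\cR .
\end{gathered}
\end{equation}

\begin{lemma}\label{lm-int}
The functional
\[
I(t):=\sum_{j<k}\iint_{x<x'}\vp_k(t,x)^2\,\vp_j(t,x')^2\,dx\,dx'
\]
satisfies $0\le I\le C\|\vp\|^4$ and
\begin{equation}
\frac{dI}{dt}+c\|\Pi\|^2\le C_*N^2\bigl\{D+(N+T^{-1/4})t^{-5/4}\bigr\}.
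\label{int}
\end{equation}
\end{lemma}

\begin{proof}
We insert \eqref{bal} for both factors. The fluxes contribute only on the
diagonal $x=x'$, and we obtain
\begin{align*}
\frac{dI}{dt}+\sum_{j<k}\int(\lambda_k-\lambda_j)\vp_j^2\vp_k^2\,dx
\le{}&2\sum_{j<k}\int\vp_j\vp_k(\vp_kF_j-\vp_jF_k)\,dx\\
&+CN^2\int\Bigl(|\vp_x|^2+\sum_j(|V_j|+|S_j|)\Bigr)dx .
\end{align*}
The sum on the left is at least $c\|\Pi\|^2$ by [A1]. By \eqref{FS},
\eqref{six} and \eqref{Z}, the first term on the right is at most
$C_*N\|\Pi\|(D^{1/2}+t^{-5/4})$. The second is at most
$CN^2(C_*D+\|\Pi\|^2+|\cR|)$. Young's inequality and the smallness of $N$ give
\eqref{int}.
\end{proof}

\subsection{Weighted estimate in $L^2$}

\begin{lemma}\label{lm-l2}
The energy $E_0:=\frac12\sum_j\int w_j\vp_j^2\,dx$ satisfies
\begin{equation}
\frac{dE_0}{dt}+cD_0+\sum_{j\ne k}\int w_jB_{jk}\vp_{j,x}\vp_{k,x}\,dx
\le C_*\|\Pi\|^2+\cR. \label{l2}
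\end{equation}
\end{lemma}

\begin{proof}
We multiply \eqref{bal} by $w_j$, sum over $j$ and integrate. Since
$|w_{j,x}\vp_jF_j|\le CZ(|\vp_x|+Z)+Cy_x|\vp|^3$, the estimates \eqref{wsign},
\eqref{FS} and Lemma \ref{lm-rem} give
\begin{equation}\label{l2a}
\begin{aligned}
\frac{dE_0}{dt}+c\int y_x|\vp^\perp|^2dx
&+\sum_{j,k}\int w_jB_{jk}\vp_{j,x}\vp_{k,x}\,dx\\
&\le\sum_j\int w_jV_j\,dx+C\|\vp_x\|\|\Pi\|+\cR .
\end{aligned}
\end{equation}
The functions $V_j$ vanish outside the shock and fan zones. Consider such a zone
$\Omega$, of index $p$. There $w_p=m=m_p$. The quadratic terms of
$\sum_jw_jV_j$ which contain only $\vp^\perp$ are bounded by
$C|\ut_x||\vp^\perp|^2\le C\ep G$. We treat the other terms in three steps.

\smallskip\noindent
\underline{\bf Step 1}. Let $\Omega$ be a fan zone. Then $\dot X=0$ and
$\lambda_p=s$, so $c_{jp}=0$ for all $j$. By \eqref{zf} and \eqref{mL}, the terms
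with $c_{pk}$, $k\ne p$, are bounded by
\[
Cm|\ut_x||\vp_p||\vp^\perp|
\le C(mL)^{1/2}(ms_x\vp_p^2)^{1/2}(y_x|\vp^\perp|^2)^{1/2}\le\eta G .
\]
Thus $\sum_jw_jV_j\le-\frac12ms_x\vp_p^2+\eta G$ in $\Omega$.

\smallskip\noindent
\underline{\bf Step 2}. Let $\Omega$ be a shock zone. By \eqref{p2} and
\eqref{zs}, we have $|c_{jk}|\le C\delta y_x$ and $|c_{jp}|\le C\delta\rho y_x$.
Also $y_x|\vp_p||\vp^\perp|\le(m\rho)^{-1/2}G$. Hence, for $j\ne p$,
\begin{gather*}
m|c_{pp}|\vp_p^2\le C\delta G,\qquad
w_j|c_{jp}\vp_j\vp_p|\le C\delta(\rho/m)^{1/2}G,\\
m|c_{pj}\vp_p\vp_j|\le C(m\delta^2/\rho)^{1/2}G\le Cm^{1/2}G .
\end{gather*}
All three are at most $\eta G$. The last one is the critical coupling; it is
here that $\rho\ge c\delta^2$ and the smallness of $m_p$ are needed. By
\eqref{p3} and \eqref{GX}, the shift terms with $j\ne p$ satisfy
\[
\int_\Omega w_j|\dot X\vp_j\,l_j\ut_x|\,dx
\le C\rho\,\delta|\dot X_p|\int_\Omega y_x|\vp^\perp|\,dx
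\le C\rho(\rho/m)^{1/2}D_0\le\eta D_0 .
\]

\smallskip\noindent
\underline{\bf Step 3}. Two terms of $w_pV_p$ remain in the shock zone. We move
them to the left-hand side and combine them with most of the viscous term of
$\vp_p$:
\[
M:=m\int_\Omega\Bigl\{\Bigl(B_{pp}-\frac{\mu_p}{40}\Bigr)\vp_{p,x}^2
+\frac12\lambda_{p,x}\vp_p^2-\dot X_p\,\vp_p\,l_p\ut_x\Bigr\}dx .
\]
Since $y_x>0$ in $\Omega$, we may write $\vp_p=\psi(y)$, and then
$\vp_{p,x}^2\,dx=y_x\psi_y^2\,dy$. By \eqref{zs} and $B_{pp}=\mu_p+O(\ep)$, we
have $(B_{pp}-\mu_p/40)\,y_x\ge\frac{19}{20}\mu_ph_0(y)$. By \eqref{shift} and
\eqref{p3},
\[
-\dot X_p\int_\Omega\vp_p\,l_p\ut_x\,dx
\ge5\mu_p\rho\,\bar\psi^2-C\ep\rho\int_0^1\psi^2dy .
\]
Together with \eqref{p2} and Lemma \ref{lm-poin}, this yields
\begin{align*}
M&\ge m\mu_p\Bigl\{\int_0^1\Bigl(\frac{19}{20}h_0\psi_y^2
+\frac12h_0''\psi^2\Bigr)dy+5\rho\bar\psi^2\Bigr\}
-C\ep m\rho\int_0^1\psi^2dy\\
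&\ge\Bigl(\frac{\mu_p}8-C\ep\Bigr)\int_\Omega m\rho\,y_x\vp_p^2\,dx .
\end{align*}

The unused part of the diagonal viscous terms in \eqref{l2a} is at least
$c\int m|\vp_x|^2dx$, because $w_j\ge m$ and $\mu_j>0$. We have therefore
produced $cD_0$ on the left-hand side. Finally
$C\|\vp_x\|\|\Pi\|\le\frac c2D_0+C_*\|\Pi\|^2$, and \eqref{l2} follows.
\end{proof}

\subsection{Estimates for derivatives}\label{sec-der}

The off-diagonal viscous terms in \eqref{l2} have no sign. They can be removed
at the cost of second derivatives.

\begin{lemma}\label{lm-cross}
Put $K_{jk}:=w_jB_{jk}/(\lambda_k-\lambda_j)$ and
$J:=\sum_{j\ne k}\int K_{jk}\vp_j\vp_{k,x}\,dx$. Then
\begin{equation}
\frac{d}{dt}(E_0+J)+cD_0\le CD_1+C_*\|\Pi\|^2+\cR. \label{cross}
\end{equation}
\end{lemma}

\begin{proof}
An integration by parts gives
\[
\frac{dJ}{dt}=\sum_{j\ne k}\int\bigl\{
K_{jk}(\vp_{j,t}\vp_{k,x}-\vp_{j,x}\vp_{k,t})
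+\vp_j(K_{jk,t}\vp_{k,x}-K_{jk,x}\vp_{k,t})\bigr\}dx .
\]
The derivatives of $w_j$ are multiplied by the component $\vp_j$ with the same
index. Hence $(|K_{jk,t}|+|K_{jk,x}|)|\vp_j|\le CZ$. Using \eqref{nondiv} and
\eqref{rem1}, we obtain
\[
\frac{dJ}{dt}\le\sum_{j\ne k}\int w_jB_{jk}\vp_{j,x}\vp_{k,x}\,dx
+C\int|\vp_x||\omega_{xx}|\,dx+\cR .
\]
The last integral is at most $(D_0D_1)^{1/2}$. Adding \eqref{l2} proves the
lemma.
\end{proof}

\begin{lemma}\label{lm-high}
There is a functional $E_1$ such that
\begin{equation}
cE_1\le\int m^{-1}(|\omega_x|^2+|\omega_{xx}|^2)\,dx\le CE_1,\qquad
\frac{dE_1}{dt}+cD_1\le\cR. \label{high}
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{normal} and \eqref{res} we have
$\omega_t+\cA(v)\omega_x-\cB(v)\omega_{xx}=f_1+f_2$, where
\begin{align*}
f_1:={}&-(\cA(v)-\cA(\vt))\vt_x+(\cB(v)-\cB(\vt))\vt_{xx}
+(\gamma(v)-\gamma(\vt))[\vt_x,\vt_x]\\
&+\dot X\vt_x-Du(\vt)^{-1}e,\\
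f_2:={}&\gamma(v)[2\vt_x+\omega_x,\omega_x].
\end{align*}
Put $Z_1:=Z+(a+N)|\omega_{xx}|$. Then
$|f_{1,x}|+|f_{1,xx}|+|f_{2,x}|\le CZ_1$ and $f_2^\one=0$. Since
$a+N\le\eta m^2$, the estimate \eqref{rem1} also holds with $Z_1$ in place of
$Z$. For $k=1,2$ the function $\omega_k:=\pd_x^k\omega$ solves
\begin{equation}
\omega_{k,t}+\cA\omega_{k,x}-(\cB\omega_{k,x})_x=M_k+(\hat M_k)_x. \label{dk}
\end{equation}
Here the coefficients are evaluated at $v$, and
\begin{align*}
M_1&:=f_{1,x}+f_{2,x}-\cA_x\omega_x,&\hat M_1&:=0,\\
M_2&:=f_{1,xx}-2\cA_x\omega_{xx}-\cA_{xx}\omega_x,&
\hat M_2&:=\cB_x\omega_{xx}+f_{2,x}.
\end{align*}
We have $|M_k|+|\hat M_k|\le CZ_1$ and $\hat M_k^\one=0$.

Multiply \eqref{dk} by $m^{-1}A^0(v)\omega_k$ and integrate by parts. As $A^0$
is block diagonal, $\hat M_k$ meets only the component $\omega^\two_{k,x}$ of
$\omega_{k,x}$. By \eqref{wm} and \eqref{normal},
\[
|(m^{-1}A^0)_x|+|(m^{-1}A^1)_x|\le\eta m,\qquad
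|(m^{-1}A^0)_t|\le\eta m+C_*|\omega^\two_{xx}| .
\]
Hence
\begin{align*}
&\frac12\frac d{dt}\int m^{-1}\langle A^0\omega_k,\omega_k\rangle\,dx
+c\int m^{-1}|\omega^\two_{k,x}|^2dx\\
&\quad\le\int\Bigl\{\eta m|\omega_k|(|\omega_k|+|\omega^\two_{k,x}|)
+Cm^{-1}Z_1(|\omega_k|+|\omega^\two_{k,x}|)
+C_*|\omega^\two_{xx}||\omega_k|^2\Bigr\}dx .
\end{align*}
The first two terms give $\cR$ by \eqref{equiv} and \eqref{rem1}. The third
gives at most $C_*N\|\omega^\two_{xx}\|_{H^1}\|\omega_k\|$, which is also $\cR$.
Summing over $k$, we get
\begin{equation}
\frac12\frac d{dt}\sum_{k=1}^2\int m^{-1}\langle A^0\omega_k,\omega_k\rangle\,dx
+c\int m^{-1}\bigl(|\omega^\two_{xx}|^2+|\omega^\two_{xxx}|^2\bigr)dx\le\cR.
\label{h1}
\end{equation}

By the theorem of Shizuta and Kawashima \cite{sk}, [A2] and [A3] imply that
there is a constant skew-symmetric matrix $\cK$ for which the symmetric part of
$\cK\cA+B^0$ is positive definite at $u_*$, and hence nearby. We have
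\begin{align*}
\frac d{dt}\int m^{-1}\langle\cK\omega_x,\omega_{xx}\rangle\,dx
=\int\bigl\{&2m^{-1}\langle\cK\omega_{xt},\omega_{xx}\rangle
+(m^{-1})_t\langle\cK\omega_x,\omega_{xx}\rangle\\
&-(m^{-1})_x\langle\cK\omega_x,\omega_{xt}\rangle\bigr\}dx .
\end{align*}
By \eqref{dk}, $\omega_{xt}=-\cA\omega_{xx}+O(|\omega^\two_{xxx}|+Z_1)$. The
terms with derivatives of $m$ give $\cR$ by \eqref{wm}. Young's inequality then
yields
\begin{equation}\label{h2}
\begin{aligned}
\frac d{dt}\int m^{-1}\langle\cK\omega_x,\omega_{xx}\rangle\,dx
&+c\int m^{-1}|\omega_{xx}|^2dx\\
&\le C\int m^{-1}\bigl(|\omega^\two_{xx}|^2+|\omega^\two_{xxx}|^2\bigr)dx+\cR .
\end{aligned}
\end{equation}
We add to \eqref{h1} a small multiple of \eqref{h2}, with a factor depending
only on the system. The resulting functional $E_1$ satisfies \eqref{high}.
\end{proof}

\begin{proof}[\underline{Proof of Proposition {\rm\ref{pro-ap}}}]
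Put
\[
\mathcal E:=E_0+J+\Lambda E_1+\Lambda_*I .
\]
By \eqref{equiv} and $a\le\eta m\le\eta w_k$ for all $k$, we have
\[
|J|\le C\sum_j\int w_j|\vp_j|(|\omega_x|+a|\vp|)\,dx\le\tfrac12E_0+CE_1 .
\]
We choose $\Lambda$, depending only on the system, so large that $\Lambda E_1$
dominates the last term and that \eqref{high} absorbs the term $CD_1$ in
\eqref{cross}. We then choose $\Lambda_*$, depending on the pattern, so that
\eqref{int} absorbs $C_*\|\Pi\|^2$. The right-hand side of \eqref{int} carries
the factor $N^2$, so it is still $\cR$ after multiplication by $\Lambda_*$. Thus
\[
c_*\|\vp\|_{H^2}^2\le\mathcal E\le C_*\|\vp\|_{H^2}^2,\qquad
\frac{d\mathcal E}{dt}+cD\le\eta D+C_*(N+T^{-1/4})t^{-5/4}.
\]
The constant $c$ does not depend on the pattern. We can therefore choose
$\ep_0$, and then $\ep_2$, so that $\eta\le c/2$. Integration in $t$ gives
\[
N^2+\int_T^{T_1}D\,dt\le C_*\|\vp(T)\|_{H^2}^2+C_*(N+T^{-1/4})T^{-1/4}.
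\]
Young's inequality and \eqref{GX} now give \eqref{apri}.
\end{proof}

\subsection{Proofs of Theorems \ref{th-main} and \ref{th-shock}}

By \eqref{close}, we have $\|\vp(T)\|_{H^2}\le C_*(N_0+T^{-1/4})$. As long as
the hypotheses of Proposition \ref{pro-ap} hold, \eqref{apri} gives
\[
N\le C_*(N_0+T^{-1/4}),\qquad
|X_p(t)|\le\sqrt t\,\Bigl(\int_T^t\dot X_p^2\,d\tau\Bigr)^{1/2}
\le C_*(N_0+T^{-1/4})\sqrt t .
\]
If $\ep_1$ is small and $T_0$ is large, these bounds imply
$N+T^{-1/4}\le\ep_2/2$ and $|X_p|\le\sqrt t/2$. In particular, a shock zone
never reaches the adjacent fan zone. Lemma \ref{local} and a continuation
argument then give a global solution, for which \eqref{apri} holds with
$T_1=\infty$. Together with \eqref{close}, this proves \eqref{stab}.

By \eqref{nondiv}, $\|\vp_t\|$ is bounded in time. Hence so is
$\frac d{dt}\|\vp_x\|^2=-2\int\vp_{xx}\cdot\vp_t\,dx$. Since $\|\vp_x\|^2$ is
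integrable, it tends to zero. The inequalities
\[
\|\vp\|_{L^\infty}^2\le C\|\vp\|\|\vp_x\|,\qquad
\|\vp_x\|_{L^\infty}^2\le C\|\vp_x\|\|\vp_{xx}\|,\qquad
|\dot X_p|\le C_*\|\vp\|_{L^\infty}
\]
and \eqref{close} give the convergence of $u-\bar u$ and of $\dot X_p$. For
$t\ge t_1\ge T$ we also have
$|X_p(t)|\le|X_p(t_1)|+\sqrt t\,\|\dot X_p\|_{L^2(t_1,\infty)}$. Letting
$t\to\infty$ and then $t_1\to\infty$ shows that $X_p=o(\sqrt t)$. This proves
\eqref{conv}, and Theorem \ref{th-main} follows.

For Theorem \ref{th-shock} we may assume $N_0:=\|u_0-U\|_{H^2}>0$. Put
$T:=N_0^{-4}$, which is at least $T_0$ if $N_0$ is small. We apply Theorem
\ref{th-main} to the datum $u_0(x-\sigma T)$ at time $T$, and translate back in
$t$ and $x$. Since $T^{-1/4}=N_0$, the assertions follow from \eqref{stab} and
\eqref{conv}. \qed

\end{document}
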